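\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\sfa}{\mathsf{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sd}{\bigtriangleup}
\renewcommand{\c}{\curvearrowright}
\newcommand{\defeq}{\coloneqq}
\numberwithin{equation}{section}

\begin{document}

\title{Mixing actions of inner amenable groups and central sequences}
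\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a countably infinite group has a free mixing p.m.p.\ action with stable orbit equivalence relation if and only if it is inner amenable and has the Haagerup property.
The same groups arise if the relation is only required to be Schmidt or inner amenable, or if the associated factor is required to be McDuff.
We also construct a free mixing action of a non-amenable group whose factor has two Cartan subalgebras that are not conjugate by any automorphism.
This answers a question of Popa.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countably infinite group.
Following Effros \cite{effros}, we call $G$ \textit{inner amenable} if it carries a sequence of probability measures which tends to zero pointwise and is asymptotically invariant in $\ell^1(G)$ under conjugation.
This property is forced by several kinds of central sequences attached to a free ergodic probability-measure-preserving (p.m.p.)\ action $G\c (X, \mu)$ with orbit equivalence relation $\calr$.
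The action is \textit{stable} if $\calr \cong \calr \times \calr_0$, where $\calr_0$ is the ergodic hyperfinite relation of type $\mathrm{II}_1$, and it is \textit{Schmidt} if the full group $[\calr]$ has a non-trivial central sequence.
Kida and Tucker-Drob \cite{ktd} defined inner amenability for $\calr$ itself, and placed it in the chain
\[\calr \text{ is stable}\ \Rightarrow \ \calr \text{ is Schmidt}\ \Rightarrow \ \calr \text{ is inner amenable}\ \Rightarrow \ G \text{ is inner amenable}.\]
Jones and Schmidt \cite[Problem 4.2]{js} asked whether every inner amenable group has a stable action, and Schmidt \cite[Problem 4.6]{sch} asked the same for Schmidt actions.
Kida \cite{kida-inn} answered the first question negatively by means of property (T).
Stable or Schmidt actions of various classes of groups are constructed in \cite{kida-stab}, \cite{kida-srt}, \cite{ktd-fc} and \cite{td}.

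In these constructions, central sequences typically come from a subgroup which acts compactly or far from ergodically.
Mixing has served the opposite purpose.
Ioana \cite{i} showed that the factor of a Bernoulli shift of a non-amenable group has no non-trivial central sequence.
By \cite[Proposition 6.7]{ktd}, a free mixing action never generates an inner amenable relation if it has stable spectral gap, or if the group has an infinite subgroup with relative property (T).
There is a parallel picture for Cartan subalgebras.
The group-measure-space factors with several Cartan subalgebras found in \cite{cj}, \cite{op} and \cite{sv} come from non-mixing actions.
Popa \cite{popa-prob} asked whether a non-amenable group can have a free mixing p.m.p.\ action whose factor does not have a unique Cartan decomposition.

In this paper, we determine exactly when mixing is compatible with central sequences.

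\begin{thm}\label{thm-main}
For a countably infinite group $G$, the following conditions are equivalent:
\begin{enumerate}
\item[(1)] $G$ is inner amenable and has the Haagerup property.
\item[(2)] $G$ has a free p.m.p.\ action which is stable and mixing of all orders.
\item[(3)] $G$ has a free mixing p.m.p.\ action which is Schmidt.
\item[(4)] $G$ has a free mixing p.m.p.\ action whose orbit equivalence relation is inner amenable.
\item[(5)] $G$ has a free mixing p.m.p.\ action $G\c (X, \mu)$ such that the factor $G\ltimes L^\infty(X)$ is McDuff.
\end{enumerate}
\end{thm}

In particular, the questions of Jones--Schmidt and of Schmidt have affirmative answers for all groups with the Haagerup property, and the answers are witnessed by mixing actions.
To our knowledge, no mixing action of a non-amenable group was previously known to be stable, or even inner amenable.
The theorem applies for instance to $F_2\times \Z$ and to the Baumslag--Solitar groups.
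The correlations of the action in condition (2) can moreover be made uniformly close to those of a Bernoulli shift (Theorem \ref{thm-approx}).

A McDuff factor with a Cartan subalgebra has many unitary conjugacy classes of them, so Theorem \ref{thm-main} already answers Popa's question (Corollary \ref{cor-cartan}).
Our second theorem shows that uniqueness can fail even up to automorphisms.
It is a mixing counterpart of the example of Connes and Jones \cite{cj}.

\begin{thm}\label{thm-two}
There exist a direct sum $H$ of finite groups, a semi-direct product $G=H\rtimes F_2$, and a free mixing p.m.p.\ action $G\c (X, \mu)$ which is not Schmidt, while the factor $M=G\ltimes L^\infty(X)$ is McDuff.
Consequently $M$ has two Cartan subalgebras whose equivalence relations are not isomorphic, and which are therefore not conjugate by any automorphism of $M$.
\end{thm}

Section \ref{sec-pre} collects the facts we use.
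In Section \ref{sec-nec}, we show that each of conditions (4) and (5) implies condition (1), by adapting an argument of Ioana recorded in \cite[Lemma 6.10]{ktd}.

In Section \ref{sec-stable}, we prove the converse.
We view an action as an invariant random coloring of $G$.
From inner amenability and the Haagerup property, we build a random partial matching of $G$ which is nearly compatible with the edges of a Cayley graph and whose pairs lie far apart.
Copying colors across the matching turns it into an almost central involution, and changes all correlations by a uniformly small amount.
We then iterate.
That the Haagerup property provides almost invariant sets in mixing Gaussian actions is due to Jolissaint \cite[Chapter 2]{ccjjv}, and the uniform distance in which the iteration converges is modeled on the leash metric of Alpern \cite{alpern} and Tikhonov \cite{tik}.

In Section \ref{sec-two}, we prove Theorem \ref{thm-two} with an explicit Markov chain indexed by $F_2$.
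The use of finite conjugacy classes with uniform spectral gap goes back to Vaes \cite{vaes}, and non-commuting central sequences are obtained from finite groups in \cite{cj}, \cite{pv} and \cite{dv}.
We exclude central sequences in the full group by hypercontractivity, in the spirit of the integrality gap of Khot and Vishnoi \cite{kv}.
Section \ref{sec-ex} contains examples and a question.

All probability spaces are standard and null sets are ignored.
We reserve the letter $\mu$ for the probability measure of whichever space is under discussion.

\section{Preliminaries and notation}\label{sec-pre}

Throughout this section, $G$ is a countably infinite group.

\subsection{Central sequences}

Let $G\c (X, \mu)$ be a free ergodic p.m.p.\ action with orbit equivalence relation $\calr$.
Each $T\in [\calr]$ is of the form $Tx=t(x)x$ for a unique Borel map $t\colon X\to G$, and for $s\in G$ we have $Tsx=sTx$ if and only if $t(sx)=st(x)s^{-1}$.
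A sequence $(T_n)$ in $[\calr]$ is \textit{central} if $\mu(\{ T_nS\neq ST_n\})\to 0$ for all $S\in [\calr]$, and is \textit{trivial} if $\mu(\{ T_n\neq \mathrm{id}\})\to 0$.

\begin{thm}[{\cite[Remark 3.3 and Theorem 3.4]{js}}]\label{thm-js}
The action is stable if there exist $T_n\in [\calr]$ and Borel subsets $A_n\subset X$ such that
\begin{enumerate}
\item[(i)] $\mu(T_nB\sd B)\to 0$ for all Borel subsets $B\subset X$,
\item[(ii)] $\mu(\{ T_ns\neq sT_n\})\to 0$ and $\mu(sA_n\sd A_n)\to 0$ for all $s\in G$, and
\item[(iii)] $\liminf_n \mu(T_nA_n\setminus A_n)>0$.
\end{enumerate}
\end{thm}

We equip $G\times X$ with the product $\mu^1$ of the counting measure and $\mu$.
Its elements $(\gamma, x)$ are called \textit{arrows}, with source $x$ and range $\gamma x$.
The group $G$ acts on arrows by \textit{conjugation}, $s\cdot (\gamma, x)=(s\gamma s^{-1}, sx)$, preserving $\mu^1$.
If $\calr$ is inner amenable in the sense of \cite[Definition 3.1]{ktd}, then there are non-negative unit vectors $\xi_n\in L^1(G\times X)$ which are asymptotically invariant under conjugation, whose mass on $\{ e\} \times X$ tends to $0$, and whose mass on the arrows with source and range in $B$ tends to $\mu(B)$ for every Borel subset $B\subset X$.
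We need no other consequence of that definition.
Stable actions are Schmidt, and Schmidt actions generate inner amenable relations \cite[Proposition 3.27]{ktd}.

A separable $\mathrm{II}_1$ factor is \textit{McDuff} if it tensorially absorbs the hyperfinite $\mathrm{II}_1$ factor $R$.
By \cite{mcduff}, this holds if and only if it has two bounded central sequences which do not asymptotically commute.
The factor of a stable action is McDuff.

\subsection{Mixing actions}

A p.m.p.\ action $G\c (X, \mu)$ is \textit{mixing of all orders} if for all $k$ and all Borel subsets $A_1,\ldots, A_k\subset X$, we have $\mu(\bigcap_i g_i^{-1}A_i)\to \prod_i\mu(A_i)$ as $g_ig_j^{-1}\to \infty$ for all $i\neq j$.
It is \textit{mixing} if this holds for $k=2$.
Both properties pass to products.

\begin{thm}[\cite{td-mix}]\label{thm-free}
For a mixing p.m.p.\ action of $G$ on a non-trivial probability space, there is a finite normal subgroup of $G$ which is the stabilizer of almost every point.
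In particular, the action is free if no non-trivial element of $G$ acts trivially.
\end{thm}

A representation of $G$ is \textit{mixing} if its matrix coefficients vanish at infinity.
The tensor product of a mixing representation with any representation is mixing.
The group $G$ has the \textit{Haagerup property} if it has a mixing unitary (equivalently, orthogonal) representation with almost invariant unit vectors.

An orthogonal representation $\rho$ of $G$ gives rise to a \textit{Gaussian action} $G\c (\Omega, \mu)$ (see \cite[Appendix E]{kec}).
The space $\Omega$ is generated by jointly Gaussian centered variables $W(\eta)$, linear in $\eta$, with covariance $\langle \eta, \eta'\rangle$ and with $W(\eta)\circ g^{-1}=W(\rho(g)\eta)$.
If $\rho$ is mixing, then this action is mixing of all orders, as one checks on the functions $\exp(iW(\eta))$.

By an \textit{observable} of a p.m.p.\ action $G\c Y$, we mean a Borel map $\varphi$ from $Y$ into a finite set $\sfa$.
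For $\mathbf{g}=(g_1,\ldots, g_k)\in G^k$, let $\varphi[\mathbf{g}]$ be the distribution of $(\varphi(g_1y),\ldots, \varphi(g_ky))$ on $\sfa^k$.
Given $\sfa$-valued observables $\varphi$, $\psi$ of possibly different actions, we set
\[d_k(\varphi, \psi)\defeq \sup_{\mathbf{g}\in G^k}\Vert \varphi[\mathbf{g}]-\psi[\mathbf{g}]\Vert_{\mathrm{TV}},\]
where $\Vert \cdot \Vert_{\mathrm{TV}}$ is the supremum of the absolute value over all events.
This is a pseudo-metric, and it is non-decreasing in $k$.
For a finite subset $L\subset G$, we say that $\mathbf{g}, \mathbf{g}'\in G^k$ have \textit{the same $L$-pattern} if for all $i$ and $j$, the elements $g_ig_j^{-1}$ and $g_i'(g_j')^{-1}$ are either equal or both outside $L$.

\begin{lem}\label{lem-pattern}
Let $\varphi$ be an observable of an action which is mixing of all orders, and let $k\in \N$ and $\ve >0$.
Then for every sufficiently large finite subset $L\subset G$, we have $\Vert \varphi[\mathbf{g}]-\varphi[\mathbf{g}']\Vert_{\mathrm{TV}}<\ve$ whenever $\mathbf{g}, \mathbf{g}'\in G^k$ have the same $L$-pattern.
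\end{lem}

\begin{proof}
Otherwise there are finite sets $L_n$ increasing to $G$ and counterexamples $\mathbf{g}_n$, $\mathbf{g}_n'$ with the same $L_n$-pattern.
After passing to a subsequence, each difference $g_{n, i}g_{n, j}^{-1}$ is constant or diverges to infinity.
The corresponding difference for $\mathbf{g}_n'$ is then eventually the same constant, or diverges, respectively.
Constancy of the difference is an equivalence relation on $\{ 1,\ldots, k\}$.
For large $n$, the marginals of $\varphi[\mathbf{g}_n]$ and $\varphi[\mathbf{g}_n']$ on each class are equal and independent of $n$.
By mixing of all orders, both distributions converge to the product of these marginals, a contradiction.
\end{proof}

\section{Central sequences for mixing actions}\label{sec-nec}

\begin{prop}\label{prop-nec}
Let $G\c (X, \mu)$ be a free mixing p.m.p.\ action of a countably infinite group.
If its orbit equivalence relation is inner amenable, or if $G\ltimes L^\infty(X)$ is McDuff, then $G$ is inner amenable and has the Haagerup property.
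\end{prop}

\begin{proof}
In both cases there are unit vectors $\eta_n\in L^2(G\times X)$ which vanish on $\{ e\} \times X$, are asymptotically invariant under conjugation, and satisfy
\begin{equation}\label{eq-cross}
\sum_{g\in G}\int_{B\sd g^{-1}B}|\eta_n(g, x)|^2\, d\mu(x)\to 0
\end{equation}
for every Borel subset $B\subset X$.
In the first case, restrict $\xi_n^{1/2}$ to the complement of $\{ e\} \times X$ and normalize it.
In the second case, since $L^\infty(X)$ is abelian, there is a bounded central sequence $(a_n)$ whose distance from $L^\infty(X)$ is uniformly positive.
Let $\eta_n$ be the normalization of $a_n-E(a_n)$, where $E$ is the conditional expectation onto $L^\infty(X)$.
The left hand side of \eqref{eq-cross} is then $\Vert [\eta_n, 1_B]\Vert_2^2$.

The probability measures $p_n(g)\defeq \Vert \eta_n(g, \cdot)\Vert_2^2$ on $G$ are asymptotically invariant under conjugation, and $p_n(e)=0$.
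For $g\neq e$, by freeness, $X$ is covered by three Borel sets $B$ with $B\cap g^{-1}B=\emptyset$.
Hence $p_n(g)\to 0$ by \eqref{eq-cross}, and $G$ is inner amenable.

Let $\eta_n'$ be the orthogonal projection of $\eta_n$ onto $\ell^2(G)\otimes \C 1$, and fix $B$ with $\mu(B)=1/2$.
We have $\eta_n'(g)\to 0$ for each $g$, and $\mu(B\sd g^{-1}B)\to 1/2$ as $g\to \infty$.
If $\Vert \eta_n-\eta_n'\Vert_2\to 0$ along a subsequence, then the left hand side of \eqref{eq-cross} tends to $1/2$ along it, which is absurd.
Thus the vectors $\eta_n-\eta_n'$ have norm bounded below for large $n$.
They are asymptotically invariant in the mixing representation on $\ell^2(G)\otimes L^2_0(X)$, so $G$ has the Haagerup property.
\end{proof}

\section{Stable mixing actions}\label{sec-stable}

Throughout this section, let $G$ be a countably infinite, inner amenable group with the Haagerup property.

\subsection{A random matching}

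In the next lemma, the map $t$ describes a matching, and $b$ sends both members of each matched pair to the same one of them.
Condition (iv) says that doing so rarely brings two distant points close together.

\begin{lem}\label{lem-match}
For every non-empty finite subset $L\subset G$ and every $\delta >0$, there exist a p.m.p.\ action $G\c \Omega$ which is mixing of all orders, a Borel subset $A\subset \Omega$, and finite-valued Borel maps $t, b\colon \Omega \to G$ such that, with $T\omega \defeq t(\omega)\omega$, the following conditions hold:
\begin{enumerate}
\item[(i)] $t(T\omega)=t(\omega)^{-1}$ and $b(T\omega)t(\omega)=b(\omega)$ for almost every $\omega$.
\item[(ii)] $\mu(A\setminus T^{-1}A)\geq 1/200$.
\item[(iii)] For every $s\in L$, each of the three sets
\[sA\sd A,\quad \{ \, \omega \mid t(s\omega)\neq st(\omega)s^{-1}\, \},\quad \{ \, \omega \mid b(s\omega)\neq sb(\omega)s^{-1}\, \}\]
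has measure less than $\delta$.
\item[(iv)] For every $h\in G\setminus L$, we have $\mu(\{ \, \omega \mid b(h\omega)hb(\omega)^{-1}\in L\, \})<\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta_0\defeq \delta /13$ and $\lambda \defeq 1/20$.
Let $\rho$ be a mixing orthogonal representation of $G$ with almost invariant unit vectors.
We make three choices, in this order.

First, let $\Omega_0$ be the Gaussian action of $\rho$, and set $A\defeq \{ W(\eta_0)>0\}$, where the unit vector $\eta_0$ is so nearly invariant that $\mu(sA\sd A)<\delta_0$ for all $s\in L$.
By mixing, there is a finite set $L_0\ni e$ such that $\mu(A\setminus \gamma^{-1}A)\geq 1/5$ for all $\gamma \notin L_0$.

Second, choose a finitely supported probability measure $\xi$ on $G\setminus L_0$ such that
\[\max \xi \leq \delta_0/|L|\quad \text{and}\quad \sum_{\gamma \in G}|\xi(s\gamma s^{-1})-\xi(\gamma)|<\delta_0\ \ \text{for all}\ s\in L.\]
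Indeed, by inner amenability there are finitely supported measures satisfying the second inequality whose support avoids any given finite set, and we may average many of them with disjoint supports.

Third, let $\Omega_1$ be the Gaussian action of the tensor product of the conjugation representation on $\ell^2(G, \R)$ with $\rho$.
Given a unit vector $\eta_1$, set
\[B_\gamma \defeq \{ W(1_\gamma \otimes \eta_1)<r_\gamma \},\]
where $r_\gamma \in [-\infty, \infty)$ is determined by $\mu(B_\gamma)=\lambda \xi(\gamma)$.
Then $gB_\gamma =\{ W(1_{g\gamma g^{-1}}\otimes \rho(g)\eta_1)<r_\gamma \}$, and hence
\begin{equation}\label{eq-indep}
gB_\gamma \text{ and } g'B_{\gamma'} \text{ are independent if } g\gamma g^{-1}\neq g'\gamma'(g')^{-1}.
\end{equation}
As $\langle \rho(s)\eta_1, \eta_1\rangle \to 1$, the measure of $sB_\gamma \sd B_{s\gamma s^{-1}}$ tends to $\lambda |\xi(\gamma)-\xi(s\gamma s^{-1})|$.
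Since $\xi$ has finite support, we can fix $\eta_1$ so that
\begin{equation}\label{eq-b}
\sum_{\gamma \in G}\mu(sB_\gamma \sd B_{s\gamma s^{-1}})<\delta_0\quad \text{for all}\ s\in L.
\end{equation}

Let $\Omega \defeq \Omega_0\times \Omega_1$, which is mixing of all orders, and regard $A$ and $B_\gamma$ as subsets of $\Omega$.
Consider the set of arrows
\[\cals \defeq \{ \, (\gamma, \omega)\in G\times \Omega \mid \omega \in B_\gamma \cap A,\ \gamma \omega \notin A\, \}.\]
By independence of $\Omega_0$ and $\Omega_1$, we have $\mu^1(\cals)\geq \lambda /5$.
For $s\in L$ and $\gamma'=s\gamma s^{-1}$, the arrows of $s\cdot \cals$ labeled by $\gamma'$ are those with $\omega \in sB_\gamma \cap sA$ and $\gamma'\omega \notin sA$.
Hence by \eqref{eq-b} and independence,
\[\mu^1(s\cdot \cals \sd \cals)\leq \delta_0+2\lambda \delta_0\leq 2\delta_0.\]

For a set $\cals'$ of arrows, let $V(\cals')$ consist of those arrows in $\cals'$ which share neither their source nor their range with another arrow in $\cals'$.
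Put $V\defeq V(\cals)$.
By \eqref{eq-indep},
\[\mu^1(\cals \setminus V)\leq \sum_{\gamma \neq \gamma'}\bigl(\mu(B_\gamma \cap B_{\gamma'})+\mu(\gamma B_\gamma \cap \gamma'B_{\gamma'})\bigr)\leq 2\lambda^2,\]
so $\mu^1(V)\geq \lambda /5-2\lambda^2=1/200$.
An arrow in $V(\cals)\setminus V(\cals')$ either lies in $\cals \setminus \cals'$, or shares its source or range with an arrow in $\cals'\setminus \cals$.
The source and range maps are injective on $V(\cals)$, so the set of such arrows has measure at most $\mu^1(\cals \setminus \cals')+2\mu^1(\cals'\setminus \cals)$.
Adding the symmetric estimate and using $V(s\cdot \cals)=s\cdot V$, we get
\begin{equation}\label{eq-v}
\mu^1(s\cdot V\sd V)\leq 6\delta_0\quad \text{for all}\ s\in L.
\end{equation}

The sources of $V$ lie in $A$ and its ranges lie outside $A$.
For $(\gamma, \omega)\in V$, we can therefore set
\[t(\omega)\defeq \gamma,\quad t(\gamma \omega)\defeq \gamma^{-1},\quad b(\omega)\defeq \gamma,\quad b(\gamma \omega)\defeq e,\]
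and at all remaining points we let $t$ and $b$ be $e$.
Conditions (i) and (ii) follow.
The maps $\omega \mapsto s^{-1}t(s\omega)s$ and $\omega \mapsto s^{-1}b(s\omega)s$ are obtained from $s^{-1}\cdot V$ by the same rule.
They thus agree with $t$ and $b$ outside the sources and ranges of $s^{-1}\cdot V\sd V$, a set of measure at most $12\delta_0$ by \eqref{eq-v}.
Condition (iii) follows.

Finally, fix $h\notin L$, and suppose that $\gamma =b(\omega)$ and $\gamma'=b(h\omega)$ satisfy $\gamma'h\gamma^{-1}\in L$.
Then $\gamma'\neq h\gamma h^{-1}$, and in particular $(\gamma, \gamma')\neq (e, e)$.
If $\gamma'=e$, then $\omega \in B_\gamma$ and $\gamma$ is one of $|L|$ elements determined by $h$.
This has probability at most $\lambda |L|\max \xi$.
The case $\gamma =e$ is symmetric.
If both are non-trivial, then $\omega \in B_\gamma \cap h^{-1}B_{\gamma'}$, these two sets are independent by \eqref{eq-indep}, and there are $|L|$ choices of $\gamma'$ for each $\gamma$.
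This has probability at most $\lambda^2|L|\max \xi$.
The sum of the three bounds is less than $\delta_0$, which proves condition (iv).
\end{proof}

\subsection{Copying an observable across the matching}

\begin{prop}\label{prop-step}
Let $\varphi$ be an $\sfa$-valued observable of an action $G\c Y$ which is mixing of all orders.
Let $F\subset G$ be finite, and let $k\in \N$ and $\ve >0$.
Then there exist an action $G\c Z$ which is mixing of all orders, an $\sfa$-valued observable $\psi$ of it, a Borel subset $A\subset Z$, and a finite-valued Borel map $t\colon Z\to G$ such that, with $Tz\defeq t(z)z$,
\begin{enumerate}
\item[(i)] $d_k(\varphi, \psi)<\ve$,
\item[(ii)] $t(Tz)=t(z)^{-1}$ and $\psi(Tz)=\psi(z)$ for almost every $z$,
\item[(iii)] $\mu(\{ \, z\mid t(sz)\neq st(z)s^{-1}\, \})<\ve$ and $\mu(sA\sd A)<\ve$ for all $s\in F$, and
\item[(iv)] $\mu(A\setminus T^{-1}A)\geq 1/200$.
\end{enumerate}
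\end{prop}

\begin{proof}
Choose $L\supset F\cup \{ e\}$ as in Lemma \ref{lem-pattern} for $\varphi$, $k$ and $\ve /2$, and apply Lemma \ref{lem-match} to $L$ and $\delta \defeq \ve /(4k^2)$.
Let $Z\defeq \Omega \times Y$, pull back $A$ and $t$ to $Z$, and define
\[\psi(\omega, y)\defeq \varphi(b(\omega)y).\]
We have $\psi(T(\omega, y))=\varphi(b(T\omega)t(\omega)y)=\psi(\omega, y)$, so conditions (ii)--(iv) hold.

Fix $\mathbf{g}\in G^k$.
Conditioned on $\omega$, the distribution of $(\psi(g_i\omega, g_iy))_i$ is $\varphi[\mathbf{g}']$, where $g_i'\defeq b(g_i\omega)g_i$.
For fixed $i$ and $j$, writing $h\defeq g_ig_j^{-1}$ and $\omega'\defeq g_j\omega$, we have
\[g_i'(g_j')^{-1}=b(h\omega')hb(\omega')^{-1}.\]
Outside a set of $\omega$ of measure less than $\delta$, this element equals $h$ if $h\in L$, and lies outside $L$ if $h\notin L$, by Lemma \ref{lem-match} (iii) and (iv).
Thus $\mathbf{g}$ and $\mathbf{g}'$ have the same $L$-pattern with probability at least $1-k^2\delta$, and $\Vert \psi[\mathbf{g}]-\varphi[\mathbf{g}]\Vert_{\mathrm{TV}}\leq \ve /2+k^2\delta =3\ve /4$.
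\end{proof}

\subsection{Passing to the limit}

\begin{thm}\label{thm-approx}
Let $\varphi$ be an observable of an action $G\c Y$ which is mixing of all orders, and let $k\in \N$ and $\ve >0$.
Then there exists a free p.m.p.\ action $G\c (X, \mu)$ which is stable and mixing of all orders, and which has an observable $\psi$ with $d_k(\varphi, \psi)<\ve$.
\end{thm}

\begin{proof}
We may assume that $k\geq 2$ and $\ve <1/2$.
Let $Y_0$ be the product of $Y$ with the Bernoulli shift on $\{ 0, 1\}^G$ with uniform weights.
Let $\varphi_0\colon Y_0\to \sfa_0$ be the pair consisting of $\varphi$ and the coordinate at $e$.
Fix finite sets $F_n$ increasing to $G$, and put $\ve_n\defeq 2^{-n-1}\ve$.

We construct actions $G\c Y_n$, mixing of all orders, and observables $\varphi_n\colon Y_n\to \sfa_0\times \cdots \times \sfa_n$ by induction.
Given $\varphi_{n-1}$, choose an integer $k_n\geq \max \{ k, n, |\sfa_{n-1}|+2\}$, larger than the ones chosen before.
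Apply Proposition \ref{prop-step} to $\varphi_{n-1}$, $F_n$, $k_n$ and $\ve_n$, and let $Y_n$, $\psi_n$, $A_n$ and $t_n$ be the output.
Set $\sfa_n\defeq t_n(Y_n)\times \{ 0, 1\}$ and $\varphi_n\defeq (\psi_n, t_n, 1_{A_n})$.

We indicate the projection onto $\sfa_0\times \cdots \times \sfa_n$ by the superscript $\leq n$.
By construction, $d_{k_m}(\varphi_m^{\leq m-1}, \varphi_{m-1})<\ve_m$.
Hence for each $n$ and each tuple $\mathbf{g}$, the distributions $\varphi_m^{\leq n}[\mathbf{g}]$ converge as $m\to \infty$.
The limits define a probability measure $\mu$ on $X\defeq (\prod_n\sfa_n)^G$, invariant under the shift $(gx)(h)=x(hg)$.
The map $\theta(x)\defeq x(e)$ satisfies
\begin{equation}\label{eq-limit}
d_{k_{m+1}}(\theta^{\leq m}, \varphi_m)\leq \sum_{j>m}\ve_j=\ve_m\quad \text{for all}\ m\geq 0.
\end{equation}
The case $m=0$ provides the required observable $\psi$.
It also shows that $\theta(gx)\neq \theta(x)$ with probability at least $1/2-\ve >0$ for each $g\neq e$.

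Given finitely many cylinder sets $C_i\subset X$, the estimate \eqref{eq-limit} shows that $\mu(\bigcap_ig_i^{-1}C_i)$ is approximated by the corresponding quantity for $Y_m$, uniformly in the $g_i$.
Therefore $G\c X$ is mixing of all orders, and it is free by Theorem \ref{thm-free}.

From now on, we write the $\sfa_n$-component of $\theta$ as $(t_n, 1_{A_n})$, so that $t_n$ and $A_n$ are defined on $X$.
For $s\in G$, consider the events
\begin{gather*}
t_n(t_n(x)x)=t_n(x)^{-1},\qquad \theta^{\leq n-1}(t_n(x)x)=\theta^{\leq n-1}(x),\\
t_n(sx)=st_n(x)s^{-1},\qquad 1_{A_n}(sx)=1_{A_n}(x).
\end{gather*}
Each of them depends only on the values $\theta^{\leq n}(gx)$ for at most $|\sfa_n|+2\leq k_{n+1}$ elements $g$.
By \eqref{eq-limit} and Proposition \ref{prop-step}, their measures tend to $1$.
For the same reason, the set of $x\in A_n$ with $t_n(x)x\notin A_n$ has measure at least $1/200-\ve_n$.

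The first event is preserved by the map $x\mapsto t_n(x)x$, which is an involution on it.
Let $T_n$ be this map on the first event and the identity elsewhere.
Then $T_n$ belongs to the full group, and conditions (ii) and (iii) of Theorem \ref{thm-js} hold.
For fixed $s\in G$ and $m\in \N$, with probability tending to $1$ we have
\[\theta^{\leq m}(sT_nx)=\theta^{\leq m}(T_nsx)=\theta^{\leq m}(sx).\]
Thus $\mu(T_nB\sd B)\to 0$ for all cylinder sets $B$, and hence for all Borel sets $B$.
By Theorem \ref{thm-js}, the action is stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The implication (1)$\Rightarrow$(2) follows from Theorem \ref{thm-approx} applied to a Bernoulli shift.
The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) and (2)$\Rightarrow$(5) were recalled in Section \ref{sec-pre}.
By Proposition \ref{prop-nec}, each of (4) and (5) implies (1).
\end{proof}

\section{A mixing action with two Cartan subalgebras}\label{sec-two}

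In this section we prove Theorem \ref{thm-two}.
A typical point of our space will single out a sequence of finite normal subgroups which barely move it.
Conjugation-invariant elements of their group algebras will give central sequences in the factor.
A central sequence in the full group would instead have to select a single group element in an almost equivariant way, and we will show that this is impossible.

\subsection{The group}\label{subsec-group}

Let $F<\mathit{SL}_2(\Z)$ be the free subgroup of finite index generated by $\bigl(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\bigr)$ and $\bigl(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\bigr)$.
Let $S$ consist of these two matrices and their inverses.
Given primes $5\leq p_1<p_2<\cdots$, which will be specified in Subsection \ref{subsec-action}, we set
\[\Lambda_m\defeq \mathit{PSL}_2(\Z/p_m\Z)\quad \text{and}\quad K\defeq \prod_{m\geq 1}\Lambda_m.\]
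Reduction modulo the primes gives a homomorphism $\kappa \colon F\to K$ with dense image.
By Selberg's theorem (see \cite[Section 4.4]{lub}), there is $c>0$ such that for every continuous unitary representation $U$ of $K$ and every vector $\zeta$, the distance from $\zeta$ to the $K$-invariant vectors is at most
\begin{equation}\label{eq-selberg}
c\max_{s\in S}\Vert U(\kappa(s))\zeta -\zeta \Vert.
\end{equation}

For $m\geq 0$, set $I_m\defeq \{ 1,\ldots, m+2\}$.
For $m\geq 1$, let $V_m\defeq \Lambda_m^3$, on which $K$ acts through diagonal conjugation by $\Lambda_m$.
Let $V_{m, i}$ be a copy of $V_m$ for each $i\in I_m$, and set
\[H_m\defeq \bigoplus_{i\in I_m}V_{m, i},\quad H_{\leq m}\defeq \bigoplus_{l=1}^mH_l,\quad H\defeq \bigoplus_{m\geq 1}H_m,\quad G\defeq H\rtimes_\kappa F.\]

\subsection{The action}\label{subsec-action}

We define finite sets $\Sigma_m$, equipped with the uniform probability measures, by
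\[\Sigma_0\defeq I_0,\qquad \Sigma_m\defeq \{ \, (i, y)\mid i\in I_m,\ y\colon H_m/V_{m, i}\to \Sigma_{m-1}\, \}.\]
We call $i$ the \textit{label} of $(i, y)$.
The group $H_{\leq m}\rtimes K$ acts on $\Sigma_m$, preserving labels, as follows.
The action on $\Sigma_0$ is trivial.
The group $H_{\leq m-1}$ acts on the values of $y$, the group $H_m$ translates the argument of $y$, and $k\in K$ sends $y$ to $k\circ y\circ k^{-1}$.
Note that $V_{m, i}$ fixes every point of $\Sigma_m$ with label $i$.
Evaluation of $y$ at the trivial coset is a measure-preserving and $(H_{\leq m-1}\rtimes K)$-equivariant map $\Sigma_m\to \Sigma_{m-1}$.
Hence $H\rtimes K$ acts on the inverse limit $\Sigma \defeq \varprojlim \Sigma_m$, preserving its measure.
The \textit{$m$-th label} of a point of $\Sigma$ is the label of its image in $\Sigma_m$.

Put $\delta_m\defeq 2^{-m-1}$ and $\vartheta_m\defeq \prod_{l>m}(1-\delta_l)$, so that $\vartheta_m<1$ and $\vartheta_m\to 1$.
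Let $\mathbb{E}$ denote the projection onto the constants.
We define symmetric Markov operators $P_m$ on $L^2(\Sigma_m)$ by
\[P_m\defeq (1-\delta_m)D_m+\delta_m\mathbb{E},\]
where $D_0$ is the identity, and for $m\geq 1$, the operator $D_m$ keeps the label and applies $P_{m-1}$ independently to all values of $y$.
Since $D_m$ restricts to $P_{m-1}$ on $L^2(\Sigma_{m-1})$, there is a symmetric Markov operator $P$ on $L^2(\Sigma)$ with
\begin{equation}\label{eq-p}
P|_{L^2(\Sigma_m)}=\vartheta_mP_m+(1-\vartheta_m)\mathbb{E}=\vartheta_{m-1}D_m+(1-\vartheta_{m-1})\mathbb{E}\quad (m\geq 1).
\end{equation}
It commutes with $H\rtimes K$.

Let $X\defeq \Sigma^F$, and let $\mu$ be the law of the stationary Markov chain $(x_f)_{f\in F}$ with transition operator $P$ along each edge $\{ f, fs\}$, $s\in S$, of the Cayley tree of $F$.
The group $G$ acts on $(X, \mu)$ by
\[(hx)_f\defeq hx_f\quad (h\in H),\qquad (f'x)_f\defeq \kappa(f')x_{(f')^{-1}f}\quad (f'\in F).\]
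For a finite subtree $B\subset F$ containing $e$, we say that a function on $X$ is \textit{$(m, B)$-local} if it depends only on the images in $\Sigma_m$ of the $x_f$ with $f\in B$.
Local functions are dense in $L^2(X)$, and their $F$-translates are local.

It remains to choose the primes.
Let $Y$ be a finite set with the uniform measure and let $J$ be countable.
A function in $L^2(Y^J)$ has \textit{degree at most $d$} if it is in the closed span of the functions depending on at most $d$ coordinates.
By hypercontractivity \cite[Theorem 10.21]{od}, such a function satisfies $\Vert f\Vert_4\leq C\Vert f\Vert_2$, where $C$ depends only on $d$ and $|Y|$.
Let $C_m$ be this constant for $Y=\Sigma_{m-1}$ and $d=2^m$.
It depends only on $m$ and $p_1,\ldots, p_{m-1}$.
Let $N_m$ be the smallest size of a non-trivial conjugacy class of $\Lambda_m$.
Since $\Lambda_m$ is simple, we have $N_m!\geq |\Lambda_m|$.
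We may therefore choose the $p_m$ inductively so that
\begin{equation}\label{eq-primes}
C_m^2N_m^{-1/2}\leq 1/4\quad \text{for all}\ m\geq 1.
\end{equation}

\begin{lem}\label{lem-mixing}
The action $G\c (X, \mu)$ is mixing and free.
\end{lem}

\begin{proof}
Let $\varphi$, $\psi$ be $(m, B)$-local functions with mean zero, bounded by $1$.
We show that $\langle g\varphi, \psi \rangle \to 0$ as $g=hf\to \infty$, where $h\in H$ and $f\in F$.

Suppose first that $f\to \infty$.
The function $g\varphi$ depends only on the coordinates in $fB$.
Let $f_0\in B$ be the vertex nearest to $fB$, and let $r$ be the distance between the two subtrees.
By \eqref{eq-p}, the algebra $L^2(\Sigma_m)$ is $P$-invariant, so the conditional expectation $\psi_0$ of $\psi$ given $x_{f_0}$ is a mean zero function in $L^2(\Sigma_m)$.
The Markov property and \eqref{eq-p} give $|\langle g\varphi, \psi \rangle |\leq \Vert P^r\psi_0\Vert_2\leq \vartheta_m^r\to 0$, uniformly in $h$.

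It remains to treat the case where $f$ is fixed, and we may then assume that $f=e$.
Let $n>m$ and $h\in H_{\leq n}\setminus H_{\leq n-1}$, and let $h_n$ be the component of $h$ in $H_n$.
By \eqref{eq-p}, the law of the $\Sigma_n$-valued chain on $B$ is within $|B|(1-\vartheta_{n-1})$ in total variation of the following law: choose one label $i\in I_n$ uniformly for all vertices, and run an independent stationary $P_{n-1}$-chain for each coset in $H_n/V_{n, i}$.
Under the latter law and given $i$, the function $\psi$ depends only on the chain at the trivial coset, and $h\varphi$ only on the chain at $h_nV_{n, i}$.
These cosets are distinct for all but at most one $i$, and the conditional mean of $\psi$ does not depend on $i$.
Hence $|\langle h\varphi, \psi \rangle |\leq 4|B|(1-\vartheta_{n-1})+2/|I_n|$, which tends to $0$ as $n\to \infty$.
Thus the action is mixing.

By Theorem \ref{thm-free}, almost every stabilizer is a fixed finite normal subgroup of $G$.
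It lies in $H$ because $F$ is torsion-free.
If $h\in H_{\leq n}\setminus H_{\leq n-1}$, then $h_n\notin V_{n, i}$ for some $i$, and $h$ moves some point of $\Sigma_n$ with label $i$.
Therefore this subgroup is trivial.
\end{proof}

\subsection{Central sequences in the factor}

\begin{prop}\label{prop-mcduff}
The factor $M\defeq G\ltimes L^\infty(X)$ is McDuff.
\end{prop}

\begin{proof}
Let $\mathcal{A}_m$ be the algebra of $\Lambda_m$-invariant elements of the group algebra $\C V_m$, that is, the commutant of the diagonal copy of $\Lambda_m$.
It is a direct sum of matrix algebras indexed by pairs $(\pi, \rho)$ of irreducible representations of $V_m$ and of $\Lambda_m$.
The size of the summand is the multiplicity of $\rho$ in $\pi$, and if this is $1$, then its unit has trace $\dim \pi \dim \rho /|V_m|$.
Let $D$ be the sum of the dimensions of the irreducible representations of $\Lambda_m$, and let $k=(p_m+5)/2$ be their number.
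Then $D^2\leq k|\Lambda_m|$, so the abelian summands have total trace at most
\[D^3\cdot D/|\Lambda_m|^3\leq k^2/|\Lambda_m|\to 0.\]
Thus for all large $m$, there is a partial isometry $a_m\in \mathcal{A}_m$ with $a_m^2=0$ and $\Vert a_m\Vert_2^2\geq 1/6$.
Let $a_{m, i}\in \C V_{m, i}\subset M$ be its copy, which commutes with the unitaries $u_f$, $f\in F$.

Let $q_{m, i}\in L^\infty(X)$ be the indicator function of the event that the $m$-th label of $x_e$ is $i$.
It commutes with $\C H_m$.
Set
\[w_m\defeq \sum_{i\in I_m}q_{m, i}\, a_{m, i}.\]
This is a partial isometry with $w_m^2=0$ and $\Vert w_m\Vert_2^2\geq 1/6$, so $w_m$ and $w_m^*$ do not asymptotically commute.
It suffices to show that $(w_m)$ is central.

Clearly $w_m$ commutes with $u_h$ for $h\in H_{\leq m-1}$.
Let $B\ni e$ be a finite subtree.
Let $q_{m, i}'$ be the indicator function of the event that the $m$-th label of $x_f$ is $i$ for all $f\in B$, and put $q_m'\defeq \sum_iq_{m, i}'$.
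These projections also commute with $\C H_m$, and $\Vert 1-q_m'\Vert_2^2\leq |B|(1-\vartheta_{m-1})\to 0$ by \eqref{eq-p}.
If $f\in B$, then $u_fw_mu_f^*q_m'=w_mq_m'$.
If $\varphi$ is $(l, B)$-local and $m\geq l$, then $\varphi q_{m, i}'$ is $V_{m, i}$-invariant, and hence $[w_m, \varphi]q_m'=0$.
Thus $(w_m)$ asymptotically commutes with a generating set of $M$.
\end{proof}

\subsection{Central sequences in the full group}

We first show that almost invariant vectors depend almost only on the state at the root.
The proof is a ping-pong argument of the type used by Powers \cite{powers}.
For a finite subtree $B\subset F$, let $E_B$ be the conditional expectation onto the coordinates in $B$.
By the Markov property, $E_BE_{B'}=E_{B\cap B'}$ whenever $B\cap B'\neq \emptyset$.

\begin{lem}\label{lem-root}
Let $\mathcal{K}$ be a unitary representation of $F$, and let $\pi$ be its tensor product with the Koopman representation of $F$ on $L^2(X)$.
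Then every $\eta \in \mathcal{K}\otimes L^2(X)$ satisfies
\[(\sqrt{3}-1)\Vert \eta -E_{\{ e\}}\eta \Vert \leq \Bigl(\sum_{s\in S}\Vert \pi(s)\eta -\eta \Vert^2\Bigr)^{1/2}.\]
\end{lem}

\begin{proof}
Let $B_k\subset F$ be the ball of radius $k$.
For $k\geq 1$ and $s\in S$, let $B_k^s$ be the union of $B_{k-1}$ and the reduced words of length $k$ beginning with $s$.
Define projections
\[\Pi_s\defeq \sum_{k\geq 1}(E_{B_k^s}-E_{B_{k-1}}),\qquad \Pi_s'\defeq \sum_{k\geq 1}(E_{B_k}-E_{B_k^s}).\]
Then $\Pi_s+\Pi_s'=1-E_{\{ e\}}$, and the four projections $\Pi_s$ are mutually orthogonal by the Markov property.

We have $B_k\subset sB_{k+1}^{s^{-1}}$ and $B_k\cap sB_k=B_k^s$.
Hence a vector in the range of $E_{B_k}-E_{B_k^s}$ is measurable with respect to $sB_{k+1}^{s^{-1}}$ and is killed by $E_{sB_k}$.
Translating by $s^{-1}$, we obtain $\pi(s^{-1})\Pi_s'\pi(s)\leq \Pi_{s^{-1}}$.
It follows that
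\[\Vert \Pi_s'\eta \Vert \leq \Vert \Pi_{s^{-1}}\pi(s^{-1})\eta \Vert \leq \Vert \Pi_{s^{-1}}\eta \Vert +\Vert \pi(s^{-1})\eta -\eta \Vert.\]
Put $r\defeq \Vert \eta -E_{\{ e\}}\eta \Vert$.
Since $\sum_s\Vert \Pi_s\eta \Vert^2\leq r^2$ and $\sum_s\Vert \Pi_s'\eta \Vert^2\geq 3r^2$, the lemma follows from Minkowski's inequality.
\end{proof}

We next put coordinates on $\Sigma$.
Identify all the sets $H_m/V_{m, i}$, $i\in I_m$, with one pointed set $J_m$, the trivial coset being the base point.
Then $\Sigma_m=I_m\times \Sigma_{m-1}^{J_m}$.
Iterating this identification, we view $\Sigma$ as a product probability space indexed by the nodes of a tree.
Each node has a level $l\geq 0$ and one parent, carries a coordinate in $I_l$, and has $|J_l|$ children of level $l-1$ if $l\geq 1$.
The coordinates at and below a node of level $l$ form a copy of $\Sigma_l$, which we call an \textit{$l$-block}.
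In these terms the definitions give the following two facts:
\begin{enumerate}
\item[(a)] The operator $P$ marks each node of level $l$ independently with probability $\delta_l$, and resamples all coordinates at or below a marked node.
\item[(b)] The subgroup $\Lambda_m<K$ fixes all coordinates of level at least $m$, and for each value of these coordinates, it permutes the $(m-1)$-blocks.
\end{enumerate}

Let $\call_m\subset L^2(\Sigma)$ be the space of functions which, for almost every value of the coordinates of level at least $m$, have degree at most $2^m$ as functions of the $(m-1)$-blocks.
It is $\Lambda_m$-invariant by (b).

Decompose $L^2(\Sigma)$ orthogonally into the spaces $L^2_C$, indexed by the finite sets $C$ of nodes, where $L^2_C$ consists of the functions which depend only on the coordinates in $C$ and have mean zero in each of them.
By (a), $P$ acts on $L^2_C$ as a scalar, namely the probability that no node of $C$ is resampled.
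The space $\call_m$ is the sum of the $L^2_C$ for which $C$ meets at most $2^m$ of the $(m-1)$-blocks.
Since $(1-\delta_{m-1})^{2^m}<1/2$, we conclude that $P$ preserves $\call_m$, and that
\begin{equation}\label{eq-high}
0\leq P\leq 1\ \text{on}\ L^2(\Sigma),\qquad P\leq 1/2\ \text{on}\ \call_m^\perp.
\end{equation}

Let $\calv$ be the disjoint union of the sets $\calv_{m, i}\defeq V_{m, i}\setminus \{ e\}$, on which $K$, and hence $F$, acts.
Let $\pi$ be the representation of $F$ on $\ell^2(\calv)\otimes L^2(X)$.
We write vectors as families $\eta =(\eta_v)_{v\in \calv}$, and identify $L^2(\Sigma)$ with the functions of $x_e$.
Let $\call \subset \ell^2(\calv)\otimes L^2(\Sigma)$ be the closed subspace of all $\zeta$ such that for all $m$ and $i$, the family $(\zeta_v)_{v\in \calv_{m, i}}$ is invariant under the diagonal action of $\Lambda_m$ and consists of elements of $\call_m$.

\begin{lem}\label{lem-low}
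If $(\eta_n)$ is a bounded sequence in $\ell^2(\calv)\otimes L^2(X)$ with $\Vert \pi(s)\eta_n-\eta_n\Vert \to 0$ for all $s\in S$, then the distance from $\eta_n$ to $\call$ tends to $0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-root}, we may assume that $\eta_n\in \ell^2(\calv)\otimes L^2(\Sigma)$.
Let $U$ be the diagonal representation of $K$ on this space, which commutes with $P$.
For $s\in S$, we have $\langle \pi(s)\eta_n, \eta_n\rangle =\langle PU(\kappa(s))\eta_n, \eta_n\rangle$, and hence
\[\Vert \pi(s)\eta_n-\eta_n\Vert^2=2\langle (1-P)\eta_n, \eta_n\rangle +\Vert (U(\kappa(s))-1)P^{1/2}\eta_n\Vert^2.\]
Both terms on the right tend to $0$.
By \eqref{eq-high} and the first term, $\eta_n$ approaches the space of all $\zeta$ with $\zeta_v\in \call_m$ for $v\in \calv_{m, i}$, and $\Vert P^{1/2}\eta_n-\eta_n\Vert \to 0$.
By \eqref{eq-selberg} and the second term, $\eta_n$ approaches the $K$-invariant vectors, and hence the space of all $\zeta$ whose $(m, i)$-component is $\Lambda_m$-invariant for all $m$ and $i$.
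The projections onto these two spaces commute, and the intersection of the spaces is $\call$.
\end{proof}

\begin{lem}\label{lem-flat}
Let $(A_v)_{v\in \calv}$ be disjoint Borel subsets of $X$, and set $\eta \defeq (1_{A_v})_{v\in \calv}$.
Then $|\langle \eta, \zeta \rangle |\leq \Vert \eta \Vert \Vert \zeta \Vert /2$ for every $\zeta \in \call$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality, it suffices to prove this for each $(m, i)$-component separately, so let $v$ run through $\calv_{m, i}$.
Let $E$ be the conditional expectation on $\Sigma$ onto the coordinates of level at least $m$, and put $c_v\defeq E(|\zeta_v|^2)$.
By (b) and the invariance of $\zeta$, the function $v\mapsto c_v$ is constant on $\Lambda_m$-orbits.
Each orbit in $\calv_{m, i}$ has at least $N_m$ elements, so $c_v\leq N_m^{-1}\sum_wc_w$.
Using hypercontractivity and \eqref{eq-primes}, we get
\[E\bigl(\max_v|\zeta_v|^2\bigr)\leq \Bigl(\sum_vE(|\zeta_v|^4)\Bigr)^{1/2}\leq C_m^2\Bigl(\sum_vc_v^2\Bigr)^{1/2}\leq \frac{1}{4}\sum_vc_v.\]
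Thus $\max_v|\zeta_v|$ has $L^2$-norm at most $\Vert \zeta \Vert /2$.
Since the $A_v$ are disjoint, $|\langle \eta, \zeta \rangle |$ is at most the integral of $\max_v|\zeta_v|$ over $\bigcup_vA_v$, a set of measure $\Vert \eta \Vert^2$.
The lemma follows.
\end{proof}

\begin{prop}\label{prop-not-schmidt}
The action $G\c (X, \mu)$ is not Schmidt.
\end{prop}

\begin{proof}
Let $(T_n)$ be a central sequence in the full group, and write $T_nx=t_n(x)x$.
For each $s\in F$, we have $t_n(sx)=st_n(x)s^{-1}$ with probability tending to $1$.
The distribution of the image of $t_n$ in $F$ is therefore asymptotically invariant under conjugation.
Since $F\setminus \{ e\}$ carries no conjugation-invariant mean \cite{effros}, it follows that $\mu(\{ t_n\notin H\})\to 0$.

Enumerate the pairs $(m, i)$, and let $\sigma \colon H\setminus \{ e\} \to \calv$ send each element to its first non-trivial component.
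This map is $F$-equivariant.
Let $\eta_n$ be the family of the indicator functions of the disjoint sets
\[\{ \, x\in X\mid t_n(x)\in H\setminus \{ e\},\ \sigma(t_n(x))=v\, \},\quad v\in \calv.\]
Then $\Vert \pi(s)\eta_n-\eta_n\Vert \to 0$ for all $s\in S$, so $\eta_n$ approaches $\call$ by Lemma \ref{lem-low}.
By Lemma \ref{lem-flat}, the distance from $\eta_n$ to $\call$ is at least $\sqrt{3}\, \Vert \eta_n\Vert /2$.
Hence $\mu(\{ t_n\in H\setminus \{ e\} \})=\Vert \eta_n\Vert^2\to 0$, and $(T_n)$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-two}]
The first assertion follows from Lemma \ref{lem-mixing} and Propositions \ref{prop-mcduff} and \ref{prop-not-schmidt}.
Let $\calr$ be the orbit equivalence relation of the action.
Since $M\cong M\bar{\otimes}R$ is also the von Neumann algebra of $\calr \times \calr_0$, it has a Cartan subalgebra whose equivalence relation is stable.
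The equivalence relation $\calr$ of the Cartan subalgebra $L^\infty(X)$ is not Schmidt, and hence is not stable.
Cartan subalgebras which are conjugate by an automorphism have isomorphic equivalence relations \cite{fm}.
\end{proof}

\begin{rem}
The mixing action in Theorem \ref{thm-two} has the same factor as its product with a free ergodic p.m.p.\ action of $\Z$, but the two actions are not orbit equivalent.
The theorem also shows that, although conditions (3) and (5) of Theorem \ref{thm-main} single out the same groups, they do not single out the same actions.
\end{rem}

\section{Examples and a question}\label{sec-ex}

\begin{cor}\label{cor-cartan}
Every countably infinite, inner amenable group $G$ with the Haagerup property has a free p.m.p.\ action $G\c (X, \mu)$, mixing of all orders, such that the Cartan subalgebras of $G\ltimes L^\infty(X)$ up to unitary conjugacy are not classifiable by countable structures.
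Moreover, both this factor and the orbit equivalence relation have fundamental group $\R_+$.
\end{cor}

\begin{proof}
Take the stable action given by Theorem \ref{thm-main}.
Spaas \cite{spaas} proved the first assertion for every McDuff factor which has a Cartan subalgebra.
The second holds because $R$ and $\calr_0$ have fundamental group $\R_+$.
\end{proof}

\begin{ex}
Theorem \ref{thm-main} and Corollary \ref{cor-cartan} apply to the following groups:
\begin{itemize}
\item every group with the Haagerup property and infinite center, such as $F_2\times \Z$;
\item the Baumslag--Solitar groups, which have the Haagerup property by \cite{gj} and are inner amenable by \cite{stalder}; and
\item Thompson's group $F$, which has the Haagerup property by \cite{farley} and is inner amenable by \cite{jol}.
\end{itemize}
In particular, the assumption of stable spectral gap or relative property (T) in \cite[Proposition 6.7]{ktd} cannot be dropped, even for finitely presented non-amenable groups.
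\end{ex}

The Schmidt actions obtained in Section \ref{sec-stable} are stable, and the action in Section \ref{sec-two} is not Schmidt.
We do not know whether the remaining possibility occurs.

\begin{question}
Is there a free mixing p.m.p.\ action which is Schmidt but not stable?
\end{question}

\end{document}
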